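\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\gL}{{\Lambda}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\ini}{{\rm in}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\begin{center}
{\LARGE\bf The Chow Ring of a Regular Scheme\\[1ex] without Denominators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

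\begin{quote}
{\footnotesize {\bf Abstract}. Let $X$ be a regular separated scheme of finite type
over a Dedekind domain or over a regular local ring. We construct the intersection
product on the Chow groups of $X$ with integer coefficients, and we prove that the
filtration of $K_0(X)$ by codimension of support is multiplicative. Both results hold
with supports. For these schemes, this solves a problem going back to SGA~6, which
Gillet and Soul\'e solved after tensoring with $\QQ$ by means of Adams operations.
Our proof reduces the problem to the homology of Koszul complexes.}
\end{quote}

\bigskip

\section*{Introduction}

Much of Riemann-Roch theory was first developed with rational coefficients. For a
regular closed immersion, the denominators were removed by Jouanolou \cite{J}. K\"ock
\cite{Ko} later showed that the integral formula can be read off from the homology of
Koszul complexes, after a blow-up and an application of the excess intersection formula.
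An arbitrary closed subscheme of a regular scheme has no Koszul resolution, and in this
generality denominators occur already in the definition of the intersection product.
The purpose of this paper is to remove them.

Let us state the problem. Let $X$ be a regular scheme and $Y$ a closed subset. We write
$\CH^p_Y(X)$ for the group of cycles on $Y$ of codimension $p$ in $X$, modulo rational
equivalence on $Y$. Let $K_0^Y(X)$ be the Grothendieck group of perfect complexes on $X$
which are acyclic outside $Y$, and let $F^pK_0^Y(X)$ be the subgroup generated by the
complexes whose support has codimension at least $p$. One asks for products
\begin{equation}
\CH^p_Y(X) \otimes \CH^q_Z(X) \ra \CH^{p+q}_{Y\cap Z}(X)
\end{equation}
which are given by Serre's Tor formula \cite{Se} on cycles meeting properly, and one
asks whether
\begin{equation}
F^pK_0^Y(X) \cdot F^qK_0^Z(X) \subseteq F^{p+q}K_0^{Y\cap Z}(X).
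\end{equation}

For smooth varieties over a field, both questions are answered by reduction to the
diagonal. This method extends to schemes which are smooth over a Dedekind domain (see
\S 20.2 in \cite{Fu}). It breaks down for a regular scheme over $\ZZ$ with a singular
fibre, because the diagonal is then not a regular immersion. The construction of a Chow
ring for regular schemes is among the open problems in Expos\'e XIV of \cite{SGA6}; see
also the survey \cite{Gi}. Gillet and Soul\'e \cite{GS1} obtained (1) and (2) {\em after
tensoring with $\QQ$}. They split the filtration by Adams operations, which they defined
through the derived functors of Dold and Puppe \cite{DP}. This is why the arithmetic
Chow ring of \cite{GS2} has rational coefficients in general. Local Chern characters
(\cite{Ro}, \cite{KT}) and alterations (\cite{dJ}) give other approaches, which also
introduce denominators. An integral product would follow from Gersten's conjecture via
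Bloch's formula, but the recent preprints \cite{OA} give counterexamples to the integral
form of that conjecture in ramified mixed characteristic. As far as we know, (1) and (2)
have remained open even for regular projective schemes over $\ZZ$. We prove the
following (see Corollary 3.6, Theorem 4.3 and Corollary 4.4).

{\bf Theorem.} Let $\gL$ be a Dedekind domain or a regular local ring, and let $X$ be a
regular separated scheme of finite type over $\gL$.\\
(a) There are commutative and associative products (1) with unit $[X]$ which are given
by Serre's formula on cycles meeting properly. The ring $\CH^*(X)$ is contravariant for
all $\gL$-morphisms between such schemes, and the projection formula holds for proper
ones.\\
(b) The inclusion (2) holds, and the canonical map $\CH^*(X) \ra \gr^*K_0(X)$ is a ring
homomorphism.

By Cohen's structure theorem, this includes the regular separated schemes of finite type
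over any complete noetherian local ring. We in fact show that $X$ satisfies Poincar\'e
duality for Fulton's bivariant Chow groups with integer coefficients (see Theorem 4.1).
So the Chow groups of every scheme over $X$, however singular, form a module over
$\CH^*(X)$.

Here is the argument when $X$ is projective over $\ZZ$. Suppose that an integral closed
subscheme $V$ of $X$ is the birational image of a projective scheme $W$ whose local
rings are complete intersections. Since $X$ is regular, $g: W \ra X$ is a local complete
intersection morphism, so it has a Gysin map $g^!$. We put $[V]\cdot\beta :=
g_*g^!\beta$. This respects rational equivalence in $\beta$, but it might depend on $W$.
Let $g': W' \ra X$ be chosen in the same way for $V'$. Gysin maps commute, so
\[ g^![W'] = g^!g'^![X] = g'^!g^![X] = g'^![W] \quad \textrm{on} \quad W\times_X W'. \]
Hence $[V]\cdot[V'] = [V']\cdot[V]$. It follows that the product is independent of all
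choices and respects rational equivalence in both variables. With a regular alteration
in place of $W$, one would have to divide by its degree. We keep the degree equal to $1$
and allow $W$ to be singular, even non-normal.

The schemes $W$ are constructed in sections 1 and 2. We embed an open part of $V$ into a
torus as a complete intersection and take its closure in a regular toric scheme. This
closure is a local complete intersection if, for every valuation of the function field,
the equations can be chosen so that their initial forms are a regular sequence. We
achieve this by taking as coordinates a finite set of polynomials which is stable under
Euclidean division. The expansions we use are those of MacLane's theory of key
polynomials \cite{ML}. Adding such polynomials as coordinates and then modifying
torically is the idea behind Teissier's approach to local uniformization \cite{Tei}, and
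the passage from initial forms to the closure is modelled on Tevelev's tropical
compactifications \cite{Tev}. Related results are the Cohen-Macaulay models of Kawasaki
\cite{Ka} and \v{C}esnavi\v{c}ius \cite{Ce} and, for a single valuation, the work of
Popescu and of Novacoski and Spivakovsky on valuation rings as limits of complete
intersections.

In section 3, we compare Gysin maps with Koszul complexes and prove (2). As in section 4
of \cite{Ko}, a blow-up reduces the comparison to codimension $1$. Regular local base
rings are reached through an approximation theorem of Popescu \cite{Po}. In section 4, we
construct the Chow ring. The formal part of that section follows the work of Kleiman and
Thorup \cite{KT} and of Vistoli \cite{Vi} on duality with rational coefficients.

\bigskip

\section*{\S 1 Initial Forms and Euclidean Division}

This section is about fields only. We define good systems of generators of a field
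extension. Then we show that they exist, first for simple extensions and then in general.

Let $L/K$ be a finitely generated field extension of transcendence degree $n$. Let
$\phi = (\phi_1, \ldots, \phi_N)$ be a tuple of non-zero elements which generate the
field $L$ over $K$. We write $K[y^\pm]$ for the ring of Laurent polynomials in $y_1,
\ldots, y_N$. The kernel $I_\phi$ of the homomorphism $K[y^\pm] \ra L$, $y_i \mapsto
\phi_i$, is a prime ideal of height $N-n$. A {\em system of equations for $\phi$} is a
sequence of $N-n$ generators of $I_\phi$. A {\em term} is an element $cy^m$ with $c \in
K^\times$ and $m \in \ZZ^N$. An element of $L^\times$ is {\em monomial in $\phi$} if it
is the value of a term at $\phi$.

Let $v$ be a valuation of $L$ with residue field $\kappa$. It may have any rank, and it
need not be trivial on $K$. For $0 \neq F = \sum c_m y^m \in K[y^\pm]$, we choose a term
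$\mu$ of $F$ for which $v(\mu(\phi))$ is minimal, and we put
\[ \ini_v(F) := \sum_m \overline{\left(c_m\phi^m/\mu(\phi)\right)}\; y^m
\;\in\; \kappa[y^\pm]. \]
This {\em initial form} is non-zero and well-defined up to a factor in $\kappa^\times$.
If $F \in I_\phi$, it vanishes at the point $1 = (1, \ldots, 1)$ of $\GG_{m,\kappa}^N$.

{\bf Definition 1.1.} A system of equations for $\phi$ is {\em $v$-regular} if the
closed subscheme of $\GG_{m,\kappa}^N$ defined by its initial forms has dimension at most
$n$ at the point $1$. The tuple $\phi$ is {\em good} if there is a finite set of systems
of equations for $\phi$ which contains a $v$-regular system for every valuation $v$ of
$L$.

{\bf Example 1.2.} Let $t$ be transcendental over $K$, let $\pi \in K^\times$, and let
$\phi = (t,\; t^2 - \pi,\; t^2 - \pi^2t - \pi)$. Suppose that $v(\pi) > 0$ and
$v(\phi_2) > v(\pi)$. The obvious equations $y_2 - y_1^2 + \pi$ and $y_3 - y_1^2 +
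\pi^2y_1 + \pi$ both have the initial form $y_1^2 - 1$, so they are not a $v$-regular
system. We get a $v$-regular system if we replace the second equation by $y_3 - y_2 +
\pi^2y_1$, which comes from dividing $\phi_3$ by $\phi_2$.

{\bf Lemma 1.3.} Let $L = K(t)$, where $t$ is algebraic or transcendental over $K$. Let
$\Sigma \subset L^\times$ be a finite set. Then there is a good tuple $\phi$ such that
all elements of $\Sigma$ are monomial in $\phi$.

{\bf Proof.} If $L = K$, we take the empty tuple. So let $t \notin K$. We choose a finite
set $\Phi \subset K[s]$ of monic polynomials of positive degree, with $s \in \Phi$, such
that every element of $\Sigma$ is a scalar times a Laurent monomial in the non-zero
elements $g(t)$, $g \in \Phi$. If $t$ is algebraic, we arrange that $\Phi$ contains the
minimal polynomial of $t$ and that all its other members have smaller degree.

For $f, g \in \Phi$ with $\deg f \ge \deg g$, repeated division gives an expansion
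\begin{equation}
f = \sum_k r_k\, g^k \qquad \textrm{with } \deg r_k < \deg g.
\end{equation}
We enlarge $\Phi$ so that every non-constant $r_k$ in every such expansion is a scalar
multiple of a member of $\Phi$. To do so, we let $d$ decrease from the largest degree in
$\Phi$ to $2$. At the stage $d$, we adjoin the monic multiples of the non-constant $r_k$
for all pairs with $\deg f \ge \deg g = d$. The new polynomials have degree less than
$d$. So they create no new pair belonging to this or an earlier stage, and the final set
has the required property.

We list the members of $\Phi$ in order of non-decreasing degree, beginning with $g_1 =
s$. In the transcendental case we call them $g_1, \ldots, g_N$. In the algebraic case we
call them $g_1, \ldots, g_{N+1}$; then $g_{N+1}$ is the minimal polynomial, and we set
$y_{N+1} := 0$. Let $\phi_i := g_i(t)$ for $i \le N$. These elements are non-zero. For
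$j < i$, we take the expansion (3) with $f = g_i$ and $g = g_j$, and we put
\[ F_{ij} := y_i - \sum_k \tilde{r}_k\, y_j^k. \]
Here, $\tilde{r}_k := r_k$ if $r_k$ is constant, and $\tilde{r}_k := c\,y_l$ if $r_k =
c\,g_l$ with $c \in K^\times$. In the second case, $\deg g_l < \deg g_j$ and hence
$l < j$.

Any choice of indices $j(i) < i$ gives a system of equations $(F_{i,j(i)})_{i \ge 2}$
for $\phi$. Indeed, the equations with $2 \le i \le N$ successively identify $y_i$ with
$g_i(y_1)$. The quotient of $K[y^\pm]$ by them is therefore $K[s][(g_1\cdots
g_N)^{-1}]$. In the algebraic case, the last equation becomes $-g_{N+1}(s)$ in this
ring, and the quotient by it is $L$. There are finitely many such systems. It remains to
find a $v$-regular one for a given $v$.

We choose $j(2), j(3), \ldots$ successively. Let $C_i \subseteq (\bar{\kappa}^\times)^i$
be the set of common zeros of the initial forms of $F_{2,j(2)}, \ldots, F_{i,j(i)}$ over
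an algebraic closure $\bar{\kappa}$ of $\kappa$. We maintain an index $j \le i$ with the
following property:

$(*)$ \quad The coordinates $y_1, \ldots, y_{j-1}$ take only finitely many values on
$C_i$, and the map $y_j: C_i \ra \bar{\kappa}^\times$ has finite fibres.

For $i = 1$ we take $j = 1$. Given $j$ at the step $i$, we set $j(i+1) := j$. There are
two cases.

Suppose that $y_{i+1}$ occurs in $\ini_v(F_{i+1,j})$. Then this equation expresses
$y_{i+1}$ by the earlier coordinates. So $C_{i+1} \ra C_i$ is injective, and $(*)$ holds
for $C_{i+1}$ with the same $j$.

Suppose that $y_{i+1}$ does not occur. Then $\ini_v(F_{i+1,j})$ is a non-empty sum of
terms $c_k\eta_ky_j^k$ with distinct exponents $k$, where $c_k \in \kappa^\times$ and
$\eta_k \in \{1, y_1, \ldots, y_{j-1}\}$. Whenever non-zero values are substituted for
$y_1, \ldots, y_{j-1}$, this is a non-zero polynomial in $y_j$. By the first part of
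$(*)$, the coordinate $y_j$ takes only finitely many values on the zeros of
$\ini_v(F_{i+1,j})$ in $C_i$. By the second part, there are only finitely many such
zeros. Hence $(*)$ holds for $C_{i+1}$ with the index $i+1$.

In the transcendental case, $(*)$ shows that $\dim C_N \le 1$. In the algebraic case,
the last equation $F_{N+1,j}$ falls under the second case, so its initial form has only
finitely many zeros in $C_N$. In both cases the system is $v$-regular.

{\bf Proposition 1.4.} Let $L/K$ be a finitely generated field extension and $\Sigma
\subset L^\times$ a finite set. Then there is a good tuple $\phi$ such that all elements
of $\Sigma$ are monomial in $\phi$.

{\bf Proof.} We use induction on the number of generators, the case $L = K$ being
trivial. Let $L = K'(t)$, where the proposition holds for $K'/K$. Let $n'$ and $n''$ be
the transcendence degrees of $K'/K$ and $L/K'$. Lemma 1.3 gives a good tuple $\psi$ for
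$L/K'$ in which the elements of $\Sigma$ are monomial. We call the corresponding
variables $z$. Let $\cE''$ be a finite set of systems of equations for $\psi$ as in
Definition 1.1.

Let $\Sigma' \subset K'^\times$ consist of the non-zero coefficients of the equations in
$\cE''$, together with the coefficients of terms which represent the elements of
$\Sigma$. Let $R_0 := K[\Sigma'] \subseteq K'$. By generic flatness, there is a non-zero
$h \in R_0$ such that $R_0[h^{-1}][z^\pm]/(E'')$ is flat over $R_0[h^{-1}]$ for all $E''
\in \cE''$. By induction, there is a good tuple $\phi'$ for $K'/K$ in which $h$ and all
elements of $\Sigma'$ are monomial. We call its variables $y$, and we let $\cE'$ be a
finite set of systems for it as in Definition 1.1. The elements of $\Sigma$ are monomial
in $\phi := (\phi', \psi)$. We show that $\phi$ is good.

For each $c \in \Sigma'$, we fix a term in $K[y^\pm]$ with value $c$. Substituting these
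terms for the coefficients turns each equation $F$ of a system $E'' \in \cE''$ into an
element $\tilde{F}$ of $K[y^\pm, z^\pm]$. Let $\tilde{E}''$ be the resulting sequence.
The ring $R := K[y^\pm]/I_{\phi'}$ is a domain with fraction field $K'$, and it contains
$R_0[h^{-1}]$. For $E' \in \cE'$ and $E'' \in \cE''$, the ring
\[ K[y^\pm, z^\pm]/(E', \tilde{E}'') = R[z^\pm]/(E'') \]
is flat over $R$. So it embeds into $K'[z^\pm]/(E'') \subseteq L$. Thus $(E',
\tilde{E}'')$ generates $I_\phi$. It has the right length, so it is a system of equations
for $\phi$.

Given $v$, we choose $E'$ regular for the restriction of $v$ to $K'$, and $E''$ regular
for $v$. The terms of $\tilde{F}$ correspond bijectively to those of $F$ and have the
same values. Hence setting $y = 1$ in $\ini_v(\tilde{F})$ gives $\ini_v(F)$. So the
scheme defined by the initial forms of $(E', \tilde{E}'')$ maps to the scheme defined
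over $\kappa$ by those of $E'$, and its fibre over $1$ is defined by those of $E''$. Its
dimension at $1$ is therefore at most $n' + n'' = n$. This proves Proposition 1.4.

\bigskip

\section*{\S 2 Representing Cycles by Local Complete Intersections}

We call a noetherian scheme {\em lci} if its local rings are complete intersections. A
closed immersion of an lci scheme into a regular scheme is a regular immersion (see
Theorem 21.2 in \cite{Ma}). In this section, we use good tuples to represent every prime
cycle over a Dedekind domain by an lci scheme.

We need the following standard lemma. Let $P$ be a regular integral noetherian scheme.
Let $D = \sum D_i$ be a divisor with strict normal crossings, where the $D_i$ are regular
but may be disconnected. The blow-up of $P$ in $D_i \cap D_j$ is again regular. The
strict transforms of the $D_k$ and the exceptional divisor form a divisor of the same
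kind on it.

{\bf Lemma 2.1.} Let $\rho$ be a rational function on $P$ with divisor $\sum a_iD_i$.
After finitely many blow-ups of this type, $\rho$ or $\rho^{-1}$ is regular at each
point.

{\bf Proof.} Call a pair $(i,j)$ bad if $a_i > 0 > a_j$ and $D_i$ meets $D_j$, and call
$a_i - a_j$ its weight. It suffices to remove all bad pairs. We blow up $D_i \cap D_j$
for a bad pair of maximal weight. This separates $D_i$ from $D_j$, and the exceptional
divisor has the coefficient $a_i + a_j$. By symmetry, we may assume $a_i + a_j \ge 0$.
A new bad pair consists of the exceptional divisor and some $D_k$ with $a_k < 0$ which
met $D_i$ before. Its weight $a_i + a_j - a_k$ is smaller than the weight of the old bad
pair $(i,k)$. So the number of bad pairs of maximal weight drops, and the process ends.

{\bf Proposition 2.2.} Let $\gL$ be a Dedekind domain or a field, and let $Z$ be an
integral separated scheme of finite type over $\gL$. Then, for some $r$, there is an
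integral lci closed subscheme $W$ of $\PP^r_Z$ which maps birationally onto $Z$.

{\bf Proof.} If $Z$ lies over a closed point of $\Spec(\gL)$, we replace $\gL$ by the
residue field. So we may assume that the function field $L$ of $Z$ contains the fraction
field $K$ of $\gL$. By Chow's lemma, there is a proper birational morphism $Z_1 \ra Z$
where $Z_1$ is open in an integral closed subscheme $\bar{Z}$ of some $\PP^M_\gL$. It
suffices to find an integral lci closed subscheme $\bar{W}$ of some $\PP^r_\gL$ with a
birational morphism to $\bar{Z}$. Indeed, the preimage $W$ of $Z_1$ is then proper over
$Z$, so the immersion $W \ra \PP^r_Z$ is closed.

We first construct $\bar{W}$. We may assume that no homogeneous coordinate $z_j$
vanishes identically on $\bar{Z}$. By Proposition 1.4, there are a good tuple $\phi =
(\phi_1, \ldots, \phi_N)$ for $L/K$ and terms $\nu_0, \ldots, \nu_M$ with $\nu_j(\phi) =
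z_j/z_0$. We fix a finite set of systems of equations as in Definition 1.1. Let $\Theta$
be the finite set consisting of the $\nu_j$ and of all terms of these equations.

The torus $T := \GG^N_{m,\gL}$ acts on $(\PP^1_\gL)^N$. Consider the divisors $y_i = 0$
and $y_i = \infty$, and the fibres over the finitely many primes of $\gL$ at which the
coefficient of some member of $\Theta$ is not a unit. They are invariant and have strict
normal crossings, and the divisor of each member of $\Theta$ is a combination of them.
We apply Lemma 2.1 successively to all quotients of two members of $\Theta$. The centres
are invariant, so the action lifts at each step. We obtain a regular integral projective
$\gL$-scheme $P$ with an action $\alpha: P\times T \ra P$ and an invariant divisor $D$
such that $(P\setminus D)_K = T_K$. At each point of $P$, every non-empty subset of
$\Theta$ has a member $\mu_0$ such that $\mu/\mu_0$ is regular for all its members $\mu$.

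Let $\bar{W}$ be the schematic closure of $\Spec(K[y^\pm]/I_\phi) \subseteq T_K$ in $P$.
It is integral with function field $L$. The terms $\nu_j$ define a morphism $P \ra
\PP^M_\gL$, and this morphism maps $\bar{W}$ birationally onto $\bar{Z}$.

We now show that the ideal of $\bar{W}$ in $A := \cO_{P,x}$ is generated by a regular
sequence, for every $x \in \bar{W}$. We choose a valuation $v$ of $L$ whose ring
dominates $\cO_{\bar{W},x}$. Let $F_1, \ldots, F_e$ be a $v$-regular system from our
finite set. Let $\mu_i$ be a term of $F_i$ such that $\mu/\mu_i \in A$ for all terms
$\mu$ of $F_i$, and let $f_i := F_i/\mu_i \in A$. Then $v(\mu_i(\phi))$ is minimal among
the terms of $F_i$. So the coefficients of $\ini_v(F_i)$ are the residues of the
functions $\mu/\mu_i$ in $k(x) \subseteq \kappa$.

Let $B$ be the local ring of $P\times T$ at the point $(x,1)$. The projection and the
action give two faithfully flat local homomorphisms $\pr^*, \alpha^*: A \ra B$. We
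denote the coordinates on the second factor by $u$. For a term $\mu = cy^m$, we have
$\alpha^*\mu = (\pr^*\mu)\,u^m$. Hence, up to a unit, the image of $\alpha^*f_i$ in
\[ B/\pr^*(\fm_x)B = \cO_{T_{k(x)},1} \]
is $\ini_v(F_i)(u)$. This ring is regular of dimension $N$. By $v$-regularity, these $e$
elements of its maximal ideal have a quotient of dimension at most $N - e$. So they form
a regular sequence. By the local flatness criterion (see the corollary to Theorem 22.5
in \cite{Ma}), $\alpha^*f_1, \ldots, \alpha^*f_e$ is a regular sequence in $B$, and
$\bar{B} := B/(\alpha^*f_1, \ldots, \alpha^*f_e)$ is flat over $A$ via $\pr^*$.

Let $\delta \in A$ be a local equation of $D$, and let $h$ be either $\delta$ or a
non-zero element of $\gL$. By flatness, $\pr^*h$ is a non-zero-divisor on $\bar{B}$. As
$D$ is invariant, $\alpha^*h$ is a unit multiple of $\pr^*h$. We now use the faithful
flatness of $\alpha^*$. It shows that $f_1, \ldots, f_e$ is a regular sequence in $A$ and
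that $h$ is a non-zero-divisor on $A/(f_1, \ldots, f_e)$. So the ideal $(f_1, \ldots,
f_e)$ is the contraction of its extension to $A[\delta^{-1}]\otimes_\gL K$. In that ring
the $\mu_i$ are units, so the extension is generated by $I_\phi$. Its contraction is by
definition the ideal of $\bar{W}$. This proves Proposition 2.2.

\bigskip

\section*{\S 3 Koszul Complexes and the Topological Filtration}

We begin by recalling bivariant classes and Gysin maps. We then show that the Koszul
complex of a regular immersion acts on associated graded groups as the Gysin map does.
Together with Proposition 2.2, this attaches a bivariant class to every integral closed
subscheme of a regular scheme and proves the inclusion (2).

From now on, $\gL$ is a Dedekind domain or a regular local ring. Unless we say otherwise,
schemes are separated and of finite type over $\gL$. For an integral scheme $V$ whose
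generic point lies over the prime $\fq$ of $\gL$, we put
\[ \dim V := {\rm trdeg}(k(V)/k(\fq)) - {\rm ht}(\fq). \]
Codimensions are differences of these dimensions. Let $A_l(X)$ be the group of
$l$-dimensional cycles on $X$ modulo rational equivalence. The following material can be
found in Chapters 6 and 17 and \S 20.1 of \cite{Fu}, and in the chapter ``Chow Homology
and Chern Classes'' of \cite{St}.

A {\em bivariant class} $c \in A^p(Y\ra X)$ consists of homomorphisms $c: A_l(X') \ra
A_{l-p}(Y\times_XX')$, for all $X' \ra X$ and all $l$, which commute with proper
push-forward, flat pull-back and intersection with divisors. Bivariant classes can be
composed, restricted along morphisms $X' \ra X$, and pushed forward along proper
$X$-morphisms $Y \ra Y_1$. We call $c$ {\em central} if, for every $X' \ra X$, it
commutes with all classes in all groups $A^*(Y'\ra X')$. Flat pull-back is central, and
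the three operations just named preserve centrality.

Let $i: W \ra Q$ be a regular closed immersion of codimension $e$ with conormal sheaf
$\cC$. Here, $W$ and $Q$ may be any noetherian schemes. Let $h: X \ra Q$ be a morphism
and $Y := h^{-1}(W)$. The surjection from $\cC|_Y$ onto the conormal sheaf of $Y$ in $X$
defines the {\em Gysin class} $i^! \in A^e(Y\ra X)$. It has the following properties
(see Theorems 6.2 to 6.4 in \cite{Fu} and, in this generality, the section ``Higher
codimension gysin homomorphisms'' in \cite{St}):

(G1) The class $i^!$ is central.\\
(G2) Let $V$ be an integral scheme over $X$ such that $D := Y\times_XV$ is either $V$ or
an effective Cartier divisor on $V$. Let $\cE$ be the locally free kernel of the
surjection from $\cC|_D$ onto the conormal sheaf of $D$ in $V$. Then $i^![V] =
c_{\rm top}(\cE^\vee) \cap [D]$.

Let $G(X)$ be the Grothendieck group of coherent sheaves on $X$. Let $F_lG(X)$ be the
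subgroup generated by the classes $[\cO_V]$ of the integral closed subschemes of
dimension at most $l$. The assignment $[V] \mapsto [\cO_V]$ defines a surjection
\[ \cl: A_l(X) \ra \gr_lG(X) = F_lG(X)/F_{l-1}G(X) \]
which commutes with proper push-forward. All these groups depend only on $X_{\rm red}$.
For a closed subset $Y$ of $X$, a class $x \in K_0^Y(X)$ and a morphism $f: X' \ra X$,
the derived tensor product with $Lf^*x$ defines a map $x\,\cap: G(X') \ra G(f^{-1}Y)$.
By the projection formula, these maps commute with proper push-forward.

{\bf Definition 3.1.} The classes $x \in K_0^Y(X)$ and $c \in A^p(Y\ra X)$ are {\em
compatible} if, for all $f: X' \ra X$ and all $l$, we have
\[ x \cap F_lG(X') \subseteq F_{l-p}G(f^{-1}Y) \]
and $x \cap \cl(\beta) = \cl(c(\beta))$ in $\gr_{l-p}G(f^{-1}Y)$ for all $\beta \in
A_l(X')$.

{\bf Lemma 3.2.} Suppose that every integral scheme $V$ over $X$ admits a proper
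birational morphism $b: \tilde{V} \ra V$, with $\tilde{V}$ integral, such that $x \cap
[\cO_{\tilde{V}}]$ lies in $F_{\dim V - p}$ and represents $\cl(c[\tilde{V}])$. Then $x$
and $c$ are compatible.

{\bf Proof.} We use induction on $l$, which is possible since dimensions are bounded
below. Let $V \subseteq X'$ be integral of dimension $l$. The element $[\cO_V] -
b_*[\cO_{\tilde{V}}]$ lies in $F_{l-1}G(V)$, so $x$ maps it into $F_{l-p-1}$. The element
$x \cap b_*[\cO_{\tilde{V}}] = b_*(x \cap [\cO_{\tilde{V}}])$ lies in $F_{l-p}$ and
represents $\cl(b_*c[\tilde{V}]) = \cl(c[V])$. The lemma follows.

The next proposition is essentially classical. We include the proof because we need it
after an arbitrary base change.

{\bf Proposition 3.3.}\\
(a) Let $\cE$ be a locally free sheaf of rank $r$ on $X$. Then $\lambda_{-1}(\cE) =
\sum_k(-1)^k[\bigwedge^k\cE]$ is compatible with $c_r(\cE^\vee)$.\\
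(b) Let $i: W \ra Q$ and $h: X \ra Q$ be as above. Then $[Lh^*\cO_W] \in K_0^Y(X)$ is
compatible with $i^!$.\\
(c) Let $q: \PP^r_X \ra X$ be the projection. Let $Y_1 \subseteq \PP^r_X$ and $Y
\subseteq X$ be closed subsets with $q(Y_1) \subseteq Y$. If $x \in K_0^{Y_1}(\PP^r_X)$
is compatible with $c \in A^e(Y_1\ra\PP^r_X)$, then $Rq_*x \in K_0^Y(X)$ is compatible
with $q_*\circ c\circ q^* \in A^{e-r}(Y\ra X)$.

{\bf Proof.} In each case we apply Lemma 3.2. Let $V$ be an integral scheme over $X$.\\
(a) First, let $\cE = \cL$ be invertible. We embed $\cL|_V$ into the sheaf of rational
functions and put $\cJ := \cL|_V \cap \cO_V$. Then $[\cO_V] - [\cL|_V] = [\cO_V/\cJ] -
[\cL|_V/\cJ]$. This element lies in $F_{\dim V-1}$, and its cycle in codimension $1$ is
the divisor of the corresponding rational section of $\cL^\vee$. This settles the case
$r = 1$. In general, let $\tilde{V}$ be the closure of a rational section of the flag
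bundle of $\cE|_V$. On $\tilde{V}$, the sheaf $\cE$ has a filtration with invertible
quotients $\cL_k$. So $\lambda_{-1}(\cE) = \prod(1 - [\cL_k])$ and $c_r(\cE^\vee) = \prod
c_1(\cL_k^\vee)$ there, and we apply the first case $r$ times.\\
(b) If $V$ maps into $W$, let $\tilde{V} := V$. Otherwise, let $\tilde{V}$ be the blow-up
of $V$ in the preimage of $W$. Then (G2) applies to $\tilde{V}$; let $D$ and $\cE$ be as
there. Locally on $\tilde{V}$, the derived pull-back of $\cO_W$ is a Koszul complex.
After a change of basis, it is the Koszul complex of $(0, \ldots, 0)$ in the first case.
In the second case it is that of $(\delta, 0, \ldots, 0)$, where $\delta$ is an equation
of $D$. Hence its homology sheaves $H_k$ are locally free on $D$, and multiplication
gives isomorphisms $\bigwedge^kH_1 \cong H_k$. We have an exact sequence
\[ 0 \ra H_1 \ra \cI_W\otimes_{\cO_Q}\cO_{\tilde{V}} \ra \cI_D \ra 0. \]
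It splits locally, since $\cI_D$ is zero or invertible. Restricting it to $D$ gives $H_1
\cong \cE$. Thus
\[ [Lh^*\cO_W] \cap [\cO_{\tilde{V}}] = \lambda_{-1}(\cE) \cap [\cO_D] \quad
\textrm{in} \quad G(D), \]
and the assertion follows from (a) and (G2).\\
(c) Since $q$ is flat, base change gives $Rq_*x \cap [\cO_V] = q_*(x \cap
[\cO_{\PP^r_V}])$. This element lies in $F_{\dim V + r - e}$ and represents
$\cl(q_*\,c\,q^*[V])$.

The following lemma is only needed when $\gL$ is not a Dedekind domain. It rests on
Popescu's theorem that every regular local ring is a filtered colimit of regular local
rings essentially of finite type over $\ZZ$ (see \cite{Po}).

{\bf Lemma 3.4.} Let $X$ be regular and connected, and let $Z \subseteq X$ be an integral
closed subscheme of codimension $p$. Then there exist a regular connected separated
scheme $X_0$ of finite type over some Dedekind domain, a morphism $u: X \ra X_0$ and a
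perfect complex $M$ on $X_0$ such that $Lu^*M \cong \cO_Z$ and the support of $M$ has
codimension at least $p$.

{\bf Proof.} If $\gL$ is a Dedekind domain, we take $X_0 = X$. So let $\gL$ be a regular
local ring. We cover $X$ by finitely many open subschemes, each of which is cut out of an
open subscheme of an affine space over $\gL$ by functions $f_1, \ldots, f_s$. As $X$ is
regular, we can arrange that these functions are linearly independent in $\fm_x/\fm_x^2$
at each of their common zeros $x$.

The separated scheme $X$, these presentations and the perfect complex $\cO_Z$ are
obtained by base change from a finitely generated subring of $\gL$. The regular locus of
a scheme of finite type over $\ZZ$ is open. So, by Popescu's theorem, the inclusion of
this subring factors through a regular ring $\gL_1$ of finite type over $\ZZ$. Let $X_1$
and $M$ be the scheme and the complex obtained over $\gL_1$, and let $u: X \ra X_1$ be
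the projection. For $x \in X$, the local equations of $X_1$ are linearly independent in
$\fm_{u(x)}/\fm_{u(x)}^2$, since their images in $\fm_x/\fm_x^2$ are. Hence $u$ maps $X$
into the regular locus of $X_1$. From this locus we remove those irreducible components
of the support of $M$ which do not meet $u(X)$. Let $X_0$ be the connected component of
the remaining scheme which contains $u(X)$.

Let $Y_1$ be an irreducible component of the support of $M$ on $X_0$. Then $u^{-1}(Y_1)$
is contained in $Z$ and has a point $x$. Let $R := \cO_{X_0,u(x)}$, let $\fq \subset R$
be the prime ideal of $Y_1$, and let $R'$ be the completion of $\cO_{X,x}$. By
\cite{AFH}, the map $R \ra R'$ factors as a flat local homomorphism $R \ra R''$ with
regular closed fibre, followed by a surjection $R'' \ra R'$. The rings $R''$ and $R'$ are
regular, so the kernel of the surjection is generated by $\dim R'' - \dim R'$ elements.
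(In this paragraph, $\dim$ is the Krull dimension.) By flatness, $\dim R''/\fq R'' = \dim
R'' - {\rm ht}(\fq)$. Therefore
\[ \dim R' - {\rm ht}(\fq) \le \dim R'/\fq R' \le \dim \cO_{Z,x} = \dim R' - p, \]
and ${\rm ht}(\fq) \ge p$ as required.

{\bf Theorem 3.5.} Let $X$ be regular and connected, and let $Z \subseteq X$ be an
integral closed subscheme of codimension $p$. Then $[\cO_Z] \in K_0^Z(X)$ is compatible
with a central class $c_Z \in A^p(Z\ra X)$, and $c_Z[X] = [Z]$.

{\bf Proof.} Let $u: X \ra X_0$ and $M$ be as in Lemma 3.4, and let $Y_0$ be the support
of $M$. Then $u^{-1}(Y_0) = Z$ as sets. Since $X_0$ is regular, $K_0^{Y_0}(X_0) =
G(Y_0)$. For each integral closed subscheme $Z_0$ of $Y_0$, Proposition 2.2 gives an lci
scheme $W \subseteq \PP^r_{X_0}$ which is birational over $Z_0$. The class $[Rq_*\cO_W]$
differs from $[\cO_{Z_0}]$ by a class supported on a proper closed subset of $Z_0$. By
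noetherian induction, the classes $[Rq_*\cO_W]$ generate $G(Y_0)$. So we can write
\[ [M] = \sum_j n_j\,[Rq_*\cO_{W_j}] \quad \textrm{in} \quad K_0^{Y_0}(X_0) \]
with $n_j \in \ZZ$. Here, $i_j: W_j \ra \PP^{r_j}_{X_0}$ is a closed immersion of an lci
scheme into a regular scheme. It is therefore a regular immersion. Its codimension is
$r_j + p_j$, where $p_j \ge p$ is the codimension of the image of $W_j$ in $X_0$.

We apply $Lu^*$. By base change along the flat morphism $q$, we get
\[ [\cO_Z] = \sum_j n_j\, Rq_*[Lh_j^*\cO_{W_j}] \quad \textrm{in} \quad K_0^Z(X), \]
where $h_j: \PP^{r_j}_X \ra \PP^{r_j}_{X_0}$ is induced by $u$. By Proposition 3.3(b)
and (c), the class $Rq_*[Lh_j^*\cO_{W_j}]$ is compatible with $c_j := q_*\circ
i_j^!\circ q^* \in A^{p_j}(Z\ra X)$. The class $c_j$ is central by (G1). The summands
with $p_j > p$ lower the filtration by more than $p$, so they are compatible with $0 \in
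A^p(Z\ra X)$. Hence $[\cO_Z]$ is compatible with
\[ c_Z := \sum_{p_j = p} n_jc_j. \]
In particular, $\cl(c_Z[X])$ is the class of $[\cO_Z]\cap[\cO_X] = [\cO_Z]$. The group
$A_{\dim Z}(Z)$ is freely generated by $[Z]$. Comparing ranks at the generic point of
$Z$, we obtain $c_Z[X] = [Z]$.

{\bf Corollary 3.6} (Multiplicativity of the filtration). Let $X$ be regular, and let $Y$
and $Z$ be closed subsets. Then
\[ F^pK_0^Y(X)\cdot F^qK_0^Z(X) \subseteq F^{p+q}K_0^{Y\cap Z}(X). \]
If $f: X' \ra X$ is a morphism of regular schemes, then $Lf^*$ maps $F^pK_0^Y(X)$ into
$F^pK_0^{f^{-1}Y}(X')$.

{\bf Proof.} We may assume that $X$ and $X'$ are connected. The map $x \mapsto x \cap
[\cO_X]$ identifies $K_0^Y(X)$ with $G(Y)$ and $F^pK_0^Y(X)$ with $F_{\dim X-p}G(Y)$. So
$F^pK_0^Y(X)$ is generated by structure sheaves of integral closed subschemes of $Y$ of
codimension at least $p$ in $X$. By Theorem 3.5, the cap product with any $x \in
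F^pK_0^Y(X)$ lowers the dimension filtration by at least $p$. We apply this to $F_{\dim
X-q}G(Z)$ for the first assertion, and to $[\cO_{X'}]$ for the second.

\bigskip

\section*{\S 4 The Chow Ring}

In this section, we deduce Poincar\'e duality from Theorem 3.5 and use it to define the
intersection product. Then we compare this product with the tensor product and with
Serre's formula. Let $X$ be a regular connected scheme and $n := \dim X$, so that
$\CH^p_Y(X) = A_{n-p}(Y)$ for a closed subset $Y$. A disconnected regular scheme is
treated one component at a time.

{\bf Theorem 4.1} (Poincar\'e duality). For every morphism $Y \ra X$ and every $p \in
\ZZ$, the map
\[ A^p(Y\ra X) \ra A_{n-p}(Y), \quad c \mapsto c[X], \]
is bijective. All classes in $A^p(Y\ra X)$ are central.

{\bf Proof.} Let $V$ be an integral scheme over $X$. By Chow's lemma, there is a proper
birational morphism $b: \tilde{V} \ra V$ where $\tilde{V}$ is an integral closed
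subscheme of an open subscheme $Q$ of some $\PP^r_X$. Let $q: Q \ra X$ be the projection.
The scheme $Q$ is regular and connected, so Theorem 3.5 gives a class $c_{\tilde{V}} \in
A^*(\tilde{V}\ra Q)$. The class
\[ d_V := b_*\circ c_{\tilde{V}}\circ q^* \in A^{n-\dim V}(V\ra X) \]
is central, and $d_V[X] = b_*[\tilde{V}] = [V]$.

We first let $V$ run through the integral closed subschemes of $Y$ and push $d_V$ forward
to $Y$. This shows that every element of $A_{n-p}(Y)$ is the image of a central class.
Now suppose that $c \in A^p(Y\ra X)$ satisfies $c[X] = 0$. For every integral scheme $V$
over $X$, we have
\[ c[V] = c(d_V[X]) = d_V(c[X]) = 0 \quad \textrm{in} \quad A_*(Y\times_XV). \]
Since $c$ commutes with push-forward along closed immersions, $c = 0$. This proves both
assertions.

{\bf Definition 4.2.} Let $Y$ and $Z$ be schemes over $X$. For $\alpha \in A_k(Y)$, let
$c_\alpha \in A^{n-k}(Y\ra X)$ be the unique class with $c_\alpha[X] = \alpha$. The {\em
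intersection product} of $\alpha$ and $\beta \in A_l(Z)$ is
\[ \alpha\cdot\beta = \alpha\cdot_X\beta := c_\alpha(\beta) \in
A_{k+l-n}(Y\times_XZ). \]
For a morphism $f: X' \ra X$ with $X'$ regular and connected, we put $f^*\alpha :=
\alpha\cdot_X[X']$.

For closed subsets $Y$ and $Z$ of $X$, this is a product of the form (1).

{\bf Theorem 4.3.}\\
(a) The intersection product is commutative and associative, and $[X]$ is a unit for it.
In each variable it commutes with proper push-forward, flat pull-back, Gysin maps and
Chern classes. In particular, $\CH^*(X)$ is a commutative graded ring, and $A_*(Z)$ is a
$\CH^*(X)$-module for every scheme $Z$ over $X$.\\
(b) Let $f: X' \ra X$ and $g: X'' \ra X'$ be morphisms of regular connected schemes. Then
$f^*(\alpha\cdot\beta) = f^*\alpha\cdot f^*\beta$ and $(fg)^* = g^*f^*$. If $f$ is
proper, then $f_*(f^*\alpha\cdot\gamma) = \alpha\cdot f_*\gamma$ for all $\alpha \in
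\CH^*(X)$ and $\gamma \in \CH^*(X')$.\\
(c) For $\alpha \in \CH^p_Y(X)$ and $\beta \in \CH^q_Z(X)$, we have
\[ \cl(\alpha\cdot\beta) = \cl(\alpha)\cdot\cl(\beta) \quad \textrm{in} \quad
\gr^{p+q}K_0^{Y\cap Z}(X). \]

{\bf Proof.}\\
(a) By definition, $\alpha\cdot[X] = \alpha$. Since $c_\alpha$ is central, we have
$\alpha\cdot(\beta\cdot\gamma) = \beta\cdot(\alpha\cdot\gamma)$. Taking $\gamma = [X]$
gives commutativity. Then
\[ \alpha\cdot(\beta\cdot\gamma) = \alpha\cdot(\gamma\cdot\beta) =
\gamma\cdot(\alpha\cdot\beta) = (\alpha\cdot\beta)\cdot\gamma. \]
The compatibilities hold in the second variable because $c_\alpha$ is a central bivariant
class. They hold in the first variable by commutativity.\\
(b) The restriction of $c_\alpha$ to $X'$ maps $[X']$ to $f^*\alpha$. By Theorem 4.1 for
$X'$, it equals $c_{f^*\alpha}$. Hence
\begin{equation}
\alpha\cdot_X\gamma = f^*\alpha\cdot_{X'}\gamma
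\end{equation}
for every cycle class $\gamma$ on a scheme over $X'$. For $\gamma = f^*\beta$, the left
side is $f^*(\alpha\cdot\beta)$ by associativity, which gives the first formula. For
$\gamma = [X'']$, we get the second formula. Applying $f_*$ to (4) gives the third.\\
(c) The right side is defined by Corollary 3.6. We may assume that $\alpha = [V]$ for an
integral closed subscheme $V$ of $Y$. By Theorem 4.1, $c_\alpha$ is the push-forward of
the class $c_V$ of Theorem 3.5. This class is compatible with $[\cO_V]$, which is the
assertion.

{\bf Corollary 4.4} (Serre's formula). Let $V$ and $V'$ be integral closed subschemes of
$X$ of codimensions $p$ and $q$. Let $C$ be an irreducible component of $V\cap V'$ of
codimension $p+q$, with generic point $\eta$. Then the coefficient of $[C]$ in
$[V]\cdot[V'] \in \CH^{p+q}_{V\cap V'}(X)$ is
\[ \sum_k (-1)^k\, {\rm length}\;
\Tor_k^{\cO_{X,\eta}}(\cO_{V,\eta}, \cO_{V',\eta}). \]
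In particular, these numbers determine the product if $V$ and $V'$ meet properly.

{\bf Proof.} The length of the stalk at $\eta$ defines a homomorphism $G(V\cap V') \ra
\ZZ$ which vanishes on $F_{n-p-q-1}$. Its composition with $\cl$ is the coefficient of
$[C]$. We apply it to the formula of Theorem 4.3(c).

This completes the proof of the theorem stated in the introduction.

{\bf Remark 4.5.}\\
(a) By Theorem 4.1, our product is the only one with unit $[X]$ for which multiplication
by a fixed cycle is a bivariant class. For a smooth variety over a field, it is therefore
the usual product (see Proposition 17.4.2 in \cite{Fu}). Gillet and Soul\'e \cite{GS1}
define their product by transport along the isomorphism $\cl\otimes\QQ$. By Theorem
4.3(c), it is obtained from ours by tensoring with $\QQ$.\\
(b) The hypothesis on the base ring enters only through Lemma 3.4. We do not prove that
lemma for an arbitrary regular noetherian scheme. Nor do we prove a moving lemma: the
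construction never replaces a cycle by one in general position.

\bigskip

\end{document}
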